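\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ee}{\mathrm e}
\newcommand{\one}{\mathbf 1}

\title[Bipartite Edge Colouring in Linear Time]{Colouring the Edges of a Bipartite Graph in Linear Time When the Degree Is at Least Polylogarithmic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The edges of a bipartite graph with maximum degree $\Delta$ can be properly coloured with $\Delta$ colours. For a graph with $n$ vertices and $m$ edges, the algorithm of Cole, Ost and Schirra from 2001 finds such a colouring in time $O(m\log\Delta)$.

We give a randomized algorithm with expected running time $O(m)$, which is optimal, whenever $\Delta$ exceeds a fixed power of $\log n$. It follows that every simple bipartite graph can be $\Delta$-edge-coloured in expected time $O(m\log\log n)$. Each colour class is built by a semi-random process inside the input graph, with a greedy stage followed by a clean-up stage.
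\end{abstract}

\maketitle

\section{Introduction and Main Results}

K\H{o}nig~\cite{Konig} proved in 1916 that a bipartite graph of maximum degree $\Delta$ has a proper edge colouring with $\Delta$ colours. Computing one is a basic step in timetabling and in routing through switching networks, and the time needed was reduced in a series of papers~\cite{Gabow,GK,CH,Schrijver}. In 2001, Cole, Ost and Schirra~\cite{COS} reached $O(m\log\Delta)$ for graphs with $m$ edges. As far as we know this bound has not been improved, even with randomization; a recent table of results appears in~\cite{DHP}. The question left open is whether linear time is possible.

There are two standard approaches for a regular graph, and each loses a logarithm. The first halves the degree repeatedly along Euler tours, and so passes over the edges $\log\Delta$ times. The second removes perfect matchings one at a time. Goel, Kapralov and Khanna~\cite{GKK} find each of them in time $O(n\log n)$ by random walks. Their logarithm is that of the coupon collector: when $j$ vertices are unmatched, an augmentation costs about $n/j$ steps.

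In the \emph{semi-random graph process}~\cite{BHKPSS}, one end of each new edge is random and the other is chosen by an algorithm. There the coupon collector can be avoided. Frieze, Gao, MacRury, Pra\l{}at and Sorkin~\cite{FGMPS} build a Hamiltonian cycle in fewer than $2n$ rounds. They proceed greedily until only $o(n)$ vertices are unsaturated. A clean-up algorithm then lays down a reservoir of edges at these vertices and absorbs them by augmentations, in only $o(n)$ more rounds. We carry this plan over to edge colouring. Each colour plays its own semi-random process for $O(n)$ rounds, and the random edges are supplied by the input graph.

\subsection{Definitions}

Input graphs are given by adjacency lists and have no isolated vertices. The \emph{multiplicity} of a multigraph is the largest number of edges joining two vertices. We write $e(S,S')$ for the number of edges between disjoint sets $S$ and $S'$. Algorithms run on a random access machine with words of $O(\log m)$ bits, which can draw a uniformly random integer from a given range in constant time. The colouring returned is always proper, and only the running time is random. Logarithms written $\log$ are to base $2$, and $\|\cdot\|$ is the spectral norm.

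\subsection{Main Results: Bipartite Graphs}

\begin{theorem}\label{thm:main}
There is a constant $C$ such that a bipartite multigraph with $m$ edges, multiplicity $\mu$ and maximum degree $\Delta\ge\mu(\log m)^C$ can be properly edge-coloured with $\Delta$ colours in expected time $O(m)$.
\end{theorem}

For simple graphs, this answers the question for all $\Delta\ge(\log m)^C$. For smaller $\Delta$ we do not improve on~\cite{COS}, whose bound is then $O(m\log\log m)$. Together, the two algorithms colour \emph{every} simple bipartite graph on $n$ vertices optimally in expected time $O(m\log\log n)$.

\subsection{Main Results: General Graphs}

A general simple graph can be edge-coloured with $\Delta+1$ colours in randomized time $O(m\log\Delta)$~\cite{ABBCSZ}. Assadi~\cite{Assadi} showed that $(1+\eps)\Delta$ colours can be achieved in time $O(m\log(1/\eps))$ when $\eps\Delta$ is large compared with $\log n$. This is linear for fixed $\eps$. We obtain linear time with $(1+o(1))\Delta$ colours.

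\begin{theorem}\label{thm:general}
There is a constant $C'$ such that a simple graph with $n$ vertices, $m$ edges and maximum degree $\Delta\ge(\log n)^{C'}$ can be properly edge-coloured with $\Delta+O(\sqrt{\Delta\log n})$ colours in expected time $O(m)$.
\end{theorem}

\subsection{Further Related Works}

In our process the algorithm names its vertex before seeing the random one. On the complete graph, this variant was studied by Gao and Koerts~\cite{GaoKoerts}. Nenadov, Steger and Su~\cite{NSS} find a perfect matching and a Hamiltonian cycle of a \emph{random} graph in time $O(n)$.

Several other ingredients are borrowed. Our preprocessing uses the expander routines of Saranurak and Wang~\cite{SW}, with low-degree vertices discarded as in~\cite{KT} and with fresh samples at each level of the recursion as in~\cite{FKM}. Section~\ref{sec:split} combines Euler splitting~\cite{Gabow} with the idea of dependent rounding along cycles~\cite{GKPS}. The greedy stage is a relative of the R\"odl nibble~\cite{Rodl}, and its shrinking layers resemble those of iterative absorption~\cite{BGKLMO}. The use of expansion to bound the length of augmenting paths follows Motwani~\cite{Motwani}.

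\section{Proof of Theorem~\ref{thm:main}}

\subsection{Algorithmic Preliminaries}

We use the following two results.

\begin{theorem}[\cite{COS}]\label{thm:COS}
In a $d$-regular bipartite multigraph with $m$ edges, one can find a perfect matching in time $O(m)$ and a proper $d$-edge-colouring in time $O(m\log(2d))$.
\end{theorem}

It follows that for any $k\le d$ one can find a $k$-regular spanning subgraph in time $O(m)$. Indeed, suppose that $k\ge1$. If $d$ is odd, move a perfect matching to the output and decrease $d$ and $k$ by one. Next, split the graph along Euler tours into two $d/2$-regular halves. If $k\ge d/2$, move the first half to the output and decrease $k$ by $d/2$. In either case, continue in the second half. The costs form a geometric series.

Put $L=\lceil\log m\rceil$. We assume that $m$ is large, since otherwise any algorithm will do. An event holds \emph{with very high probability} (w.v.h.p.) if it fails with probability $\exp(-\Omega(L^2))$. We take union bounds over $m^{O(1)}$ such events without comment. Most of the work lies in colouring a constant fraction of the edges.

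\begin{proposition}\label{prop:main}
There are constants $C_0,\kappa>0$ with the following property. Let $G$ be a $d$-regular bipartite multigraph with $n$ vertices on each side, $m=nd$ edges and multiplicity $\mu$. If $d$ is a power of two and $d\ge\mu L^{C_0}$, then w.v.h.p.\ one can find $\lfloor\kappa d\rfloor$ edge-disjoint perfect matchings of $G$ in time $O(m)$.
\end{proposition}

Unless stated otherwise, $G$ is as in the proposition, and its sides are called \emph{left} and \emph{right}. Our parameters are
\[
\phi=L^{-6},\quad \gamma=\phi^2/32,\quad q=L^{30},\quad \rho=L^{-43},\quad R=\lceil1000\ln q\rceil,\quad \eps=L^{-C_1},\quad T=L^{C_2}.
\]
The integers $C_1,C_2,C_0$ are chosen in this order, each sufficiently large. Note that $n\ge d/\mu\ge L^{C_0}$, and that $K^R=L^{O(1)}$ for every constant $K$.

\subsection{Proof Overview}

A perfect matching is strongly constrained at a sparse cut of $G$, so we first remove the sparse cuts.

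\begin{lemma}[Clusters]\label{lem:clusters}
In time $O(m)$ one can w.v.h.p.\ find disjoint vertex sets, called clusters, such that:
\begin{enumerate}
\item[(a)] all but at most $m/L$ edges have both ends in the same cluster;
\item[(b)] each vertex of a cluster $A$ has degree at least $d/10$ in $G[A]$;
\item[(c)] $e(S,A\setminus S)\ge\phi d|S|/4$ for each cluster $A$ and each $S\subseteq A$ with $|S|\le|A|/2$.
\end{enumerate}
\end{lemma}

We postpone the proof to Section~\ref{sec:clusters}. Edges inside clusters are \emph{internal}, and the others are \emph{external}. For $v$ in a cluster $A$, write its degree in $G[A]$ as $y_vd$, so that $1/10\le y_v\le1$.

The algorithm then has three stages. The first colours the external edges, which are few enough for Euler splitting to be affordable. For each colour, it leaves a balanced and random-looking set of vertices to be matched inside each cluster. The second stage matches almost all of these greedily. It always aims its edges at a layer of vertices that the colour has not yet touched, so its success rate does not fall as the matching grows. The third stage is the clean-up.

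The last two stages are run for one colour after another. An exchangeability argument (Lemma~\ref{lem:ideal}) lets us analyze each colour as if it were the first, and Section~\ref{sec:supply} shows that the supply of edges does not run out.

\subsection{A Splitting Algorithm}\label{sec:split}

Direct each external edge from left to right. Add a node for each cluster $A$, and replace each internal edge $uv$ of $A$, with $u$ on the left, by two \emph{cluster arcs} $u\to A$ and $A\to v$. A \emph{class of degree $k$} is a collection of these external edges and cluster arcs in which every vertex of $G$ has degree $k$, and every cluster node has equal in-degree and out-degree. The whole collection is a class of degree $d$. We store a class by listing its external edges and the number of cluster arcs at each vertex.

To split a class of even degree $k$, pair up as many cluster arcs as possible at each vertex, and give one arc of each pair to each half. The remaining arcs, with directions ignored, form a multigraph with all degrees even. Decompose it into simple cycles by a fixed linear-time rule, and traverse each cycle in an independent random direction. Forward arcs go to the first half and backward arcs to the second. At every node, out-degree minus in-degree is the same in the two halves, so both are classes of degree $k/2$.

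Repeating this produces $d$ classes of degree one, which we call the colours. There are fewer than $2d$ classes in all, so the time taken is $O(nd+(m/L)\log d)=O(m)$. Let $U_c$ be the set of vertices that have a cluster arc in colour $c$. The external edges of colour $c$ form a perfect matching of the vertices outside $U_c$. Moreover,
\begin{equation}\label{eq:balance}
U_c\cap A\text{ has equally many left and right vertices, for every cluster }A.
\end{equation}

\begin{lemma}\label{lem:split}
Fix a colour $c$, a cluster $A$, and symmetric matrices $(M_v)_{v\in A}$ of a common order at most $m$. Put $\sigma^2=\|\sum_vM_v^2\|$. Then w.v.h.p.
\[
\Big\|\sum_{v\in A}(\one_{v\in U_c}-y_v)M_v\Big\|=O(L\sigma).
\]
\end{lemma}

\begin{proof}
Follow the classes leading to $c$, and let $Y_v$ be the number of cluster arcs at $v$ divided by the degree of the class. It starts at $y_v$ and ends at $\one_{v\in U_c}$. Condition on a class of degree $k$. In its split, $Y_v$ changes by $\pm1/k$ if $v$ has an unpaired cluster arc, and does not change otherwise.

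A simple cycle visits the node $A$ at most once. Hence the change in $\sum_vY_vM_v$ is a sum of terms $\pm(M_u\pm M_v)/k$ over disjoint pairs $\{u,v\}$, where the outer signs are independent and uniform. Since $(M_u\pm M_v)^2\preceq2M_u^2+2M_v^2$, Theorem~\ref{thm:matrix} shows that w.v.h.p.\ this change has norm $O(L\sigma/k)$. Now sum over $k=d,d/2,\dots,2$.
\end{proof}

\subsection{Simulating the Semi-Random Process}

Orient the internal edges along Euler trails, so that in-degree and out-degree differ by at most one at each vertex. For cluster vertices $u$ and $v$, let $\vec e(u,v)$ count the internal edges directed from $u$ to $v$, and put
\[
\pi(u,v)=\frac{2\,\vec e(u,v)}{d\,y_uy_v}.
\]
Then $\pi(u,v)\le200\mu/d$, and both $\sum_vy_v\pi(u,v)$ and $\sum_vy_v\pi(v,u)$ equal $1+O(1/d)$.

Give each vertex an independent uniform \emph{label} in $\{1,\dots,T\}$. The \emph{list} $\Lambda(u,\ell)$ holds the internal edges directed from $u$ to vertices with label $\ell$. Shuffle each list independently and uniformly. All of this takes time $O(m+nT)=O(m)$, and each internal edge lies in exactly one list.

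For a cluster $A$, let $B$ be the matrix with entries $e(u,v)/(d\sqrt{y_uy_v})$, where $u$ and $v$ range over the left and right vertices of $A$. Write $b_v$ for the row or column of $B$ indexed by $v$, viewed as a column vector. By Lemma~\ref{lem:clusters}(c), $G[A]$ has conductance at least $\phi/4$. By Cheeger's inequality, the two largest singular values of $B$ satisfy
\begin{equation}\label{eq:gap}
s_1(B)=1,\qquad s_2(B)\le1-\gamma.
\end{equation}
Let $U_{c,\ell}$ be the set of vertices of $U_c$ with label $\ell$.

\begin{lemma}\label{lem:typical}
W.v.h.p.\ the following hold for all colours $c$, labels $\ell$, clusters $A$ and vertices $u\in A$.
\begin{enumerate}
\item[(a)] At most $2n/T$ vertices on each side have label $\ell$, and $|\Lambda(u,\ell)|=(1\pm\eps)y_ud/(2T)$.
\item[(b)] Both $\sum_{v\in U_{c,\ell}}\pi(u,v)$ and $\sum_{v\in U_{c,\ell}}\pi(v,u)$ equal $(1\pm\eps)/T$.
\item[(c)] Summing over the left vertices of $U_{c,\ell}\cap A$, we have $\|T\sum_vb_vb_v^{\top}/y_v-B^{\top}B\|\le\eps$. The same holds for the right vertices, with $BB^\top$ in place of $B^\top B$.
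\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Hoeffding's inequality. For the rest, apply Theorem~\ref{thm:matrix} to the labels, and then Lemma~\ref{lem:split} with the labels fixed. For any $(M_v)$ as in that lemma, this gives w.v.h.p.
\[
\Big\|\sum_{v\in U_{c,\ell}\cap A}M_v-\frac1T\sum_{v\in A}y_vM_v\Big\|=O(L\sigma).
\]
For (b), take $M_v=\pi(u,v)$ or $M_v=\pi(v,u)$. For (c), take $M_v=b_vb_v^\top/y_v$ on one side and zero on the other, and note that $\|b_v\|^2\le10\mu/d$. In every case $\sigma^2=O(\mu/d)$, so $L\sigma=o(\eps/T)$.
\end{proof}

From now on we fix clusters, sets $U_c$ and labels with these properties. The shuffles remain random. By (a) and (b), and since $y_v\ge1/10$,
\begin{equation}\label{eq:present}
\text{at least a $(1-o(1))/10$ fraction of each list leads to vertices of $U_c$.}
\end{equation}

Put $a_r=a_0(2/\ee)^r$, where $a_0=\Theta(1)$ is defined by $a_0+\sum_{r=0}^{R-1}a_r=1-\rho$. Note that $L^{-O(1)}\le a_R\le q^{-300}$. Let $T_r=\lfloor a_{r-1}T\rfloor$ for $1\le r\le R$, let $T_{R+1}=\rho T$, and choose $T_0$ so that $\sum_{r=0}^{R+1}T_r=T$. Write $\beta_r=T_r/T$. Then $\beta_0=(1\pm\eps)a_0$, and $\beta_r=(1\pm\eps)a_{r-1}$ for $1\le r\le R$.

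We process the colours $c=1,\dots,\lfloor\kappa d\rfloor$ in turn. At the start of colour $c$, and independently for each side, split the labels uniformly at random into groups of sizes $T_0,\dots,T_{R+1}$. The \emph{layer} $V_r$ consists of the vertices of $U_c$ whose label lies in group $r$ of their side. The last layer $Z=V_{R+1}$ is saved for the clean-up. We need two operations.
\begin{itemize}
\item \emph{An offer from a list of length $N$.} Suppose that the current colour has already read $j$ entries of the list. With probability $j/N$, return a uniformly random one of them. Otherwise, read and return the first entry that no colour has read.
\item \emph{A draw by $u$ from $V_r$.} Choose a uniform label $\ell$ from group $r$ of the side opposite to $u$, and take an offer $uv$ from $\Lambda(u,\ell)$. If $v\in U_c$, accept it with probability $1/(10y_v)$. Repeat until an offer is accepted.
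\end{itemize}
No edge is offered to two different colours. The algorithm \emph{aborts} if some vertex needs more than $q^2$ offers within one colour. It also aborts if, at the end of a colour, the total number of offers taken from some list exceeds $1/100$ of its length. Every list has length at least $d/(25T)$, which is much larger than $q^2$. So no list ever supplies more than $1/90$ of its length, and all offers together take time $O(m)$.

An \emph{ideal run} of colour $c$ is one in which each offer is an independent uniform entry of the entire list.

\begin{lemma}[Every Colour Sees Fresh Edges]\label{lem:ideal}
For each fixed $c$, the actual run of colour $c$ can be coupled with an ideal run so that the two agree for as long as the algorithm has not aborted.
\end{lemma}

\begin{proof}
This is a case of predictable sampling from exchangeable sequences~\cite{Kallenberg}. Call the first $\lfloor N/2\rfloor$ unread entries of a list of length $N$ its \emph{window}. Given the history, the unread entries of the lists are in independent uniformly random orders. Reading one more entry shifts one window by one position, and this does not change the conditional joint distribution of the windows. So the conditional probability that the windows take any given value is a martingale.

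Stop at the start of colour $c$, or at an earlier abort. By optional stopping, the windows then have the same unconditional joint distribution as they had initially. That is, they are independent uniform samples without replacement from the entire lists. The offer rule, applied to such samples with fresh random choices, returns independent uniform entries. The actual run never reads beyond these windows.
\end{proof}

The lemma does not make different colours independent, but it does allow a union bound over them. In an ideal run, Lemma~\ref{lem:typical}(a) shows that a single offer in a draw by $u$ from $V_r$ leads to a given $v\in V_r$ and is accepted with probability $(1+O(\eps))\pi(u,v)/(10\beta_r)$. By part (b), these probabilities sum to $(1+O(\eps))/10$. Therefore
\begin{equation}\label{eq:draw}
\Prob[u\text{ draws }v]=(1+O(\eps))\,\pi(u,v)/\beta_r\qquad(v\in V_r),
\end{equation}
and different draws are independent. Each vertex will make at most $R+2q$ draws per colour, so w.v.h.p.\ the first kind of abort does not occur.

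\subsection{A Layered Greedy Algorithm}

Begin with the set $F_0=V_0$ of \emph{free} vertices. In phase $r=1,\dots,R$, each vertex of $F_{r-1}$ makes one draw from $V_r$. Each vertex of $V_r$ that was drawn is matched to a uniformly random one of the vertices that drew it. Let $F_r$ consist of the vertices of $F_{r-1}\cup V_r$ that remain unmatched. Apart from the offers, this takes time $O(n)$ per colour.

\begin{lemma}[Concentration of the Free Vertices]\label{lem:greedy}
In an ideal run, w.v.h.p.\ the following hold for all $1\le r\le R$.
\begin{enumerate}
\item[(a)] For every cluster vertex $w$, we have $\sum_{u\in F_r}\pi(u,w)=(1+o(1))a_r$.
\item[(b)] In every list whose label belongs to layer $r$, at least a $1/30$ fraction of the entries lead to vertices of $V_r$ that are not drawn in phase $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix the layers. We prove (a) by induction, with relative error at most $K^{r+1}\eps$ for a large absolute constant $K$. This is $o(1)$ by the choice of $C_1$. The case $r=0$ is Lemma~\ref{lem:typical}(b).

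Condition on a set $F_{r-1}$ satisfying the hypothesis, and put $\delta=K^r\eps$. By~\eqref{eq:draw}, the number of vertices that draw a given $v\in V_r$ is a sum of independent indicators. Each has mean at most $\eps$, and the total mean is $1+O(\delta)$. This number is therefore within total variation distance $O(\delta)$ of a Poisson variable $P$ with mean one, and the same is true if one indicator is omitted. So $v$ stays free with probability $1/\ee+O(\delta)$. A vertex of $F_{r-1}$ stays free with probability
\[
1-\E\frac1{1+P}+O(\delta)=\frac1\ee+O(\delta).
\]
Both $F_{r-1}$ and $V_r$ have total $\pi(\cdot,w)$-weight $(1+O(\delta))a_{r-1}$. Thus the sum in (a) has expectation $(1+O(\delta))a_r$. By~\eqref{eq:present}, the fraction in (b) has expectation at least $(1-o(1))/(10\ee)>1/28$.

Both quantities have the form $f=\sum_{z\in F_r}g(z)$, where $g\ge0$, $\sum_zg(z)=O(1)$, and $\eta:=\max g=O(T\mu/d)$. To prove concentration, give each $x\in F_{r-1}$ an independent random priority, and let the highest priority win at each vertex of $V_r$. Suppose that we resample the draw and priority of $x$. Only the following vertices can change status:
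\begin{itemize}
\item $x$ itself and, if $x$ was a winner, its old target and the runner-up there;
\item the new target of $x$ and the old winner there.
\end{itemize}
Hence $f$ changes by at most $5\eta$. The $g$-weights of the vertices in the first item, summed over $x$, total $O(1)$. So do the expected weights in the second item, since each target is drawn at most twice in expectation. Theorem~\ref{thm:BLM} therefore applies with $\nu=O(\eta)$. It gives $|f-\E f|=O(L\sqrt\eta)=o(\eps a_R)$ w.v.h.p., which proves (b) and completes the induction.
\end{proof}

\subsection{A Clean-up Algorithm}

It remains to match $F_R\cup Z$. As in~\cite{FGMPS}, we give the few remaining vertices many edges each, and then augment.
\begin{enumerate}
\item[(i)] (\emph{Reservoir.}) Each vertex of $Z$ makes $q$ draws from $Z$, and each vertex of $F_R$ makes $2q$ draws from $Z$. Let $\Gamma$ be the multigraph with one edge for each draw.
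\item[(ii)] (\emph{Augmentation.}) Run the Hopcroft--Karp algorithm~\cite{HK} on $\Gamma$.
\end{enumerate}

\begin{lemma}[Clean-up Algorithm]\label{lem:cleanup}
In an ideal run, w.v.h.p.\ step (ii) finds a perfect matching of $\Gamma$ in time $O(n)$.
\end{lemma}

\begin{proof}
Condition on a greedy stage satisfying Lemma~\ref{lem:greedy}. Fix a cluster $A$, and put $Z_A=Z\cap A$ and $F_A=F_R\cap A$. By~\eqref{eq:balance}, the two sides of $Z_A\cup F_A$ have the same size $n'$.

\emph{Degrees.} By~\eqref{eq:draw} and Lemma~\ref{lem:typical}(b), the expected number of times that a vertex of $Z_A$ is drawn by vertices of $Z_A$ is $(1+O(\eps))q$. By Lemma~\ref{lem:greedy}(a), the expected number of times that it is drawn by vertices of $F_A$ is $O(qa_R/\rho)=o(1)$. Chernoff's bound shows that w.v.h.p.\ each vertex of $Z_A$ has at most $L^2$ edges to $F_A$, and that all degrees in $\Gamma$ are $2q(1\pm\xi)$, where $\xi=O(L/\sqrt q)=o(\gamma)$.

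\emph{Expected cuts.} Let $D_1$ and $D_2$ be the diagonal matrices with entries $\one_{v\in Z}/(\rho y_v)$ on the left and right vertices of $A$. Put $W=D_1^{1/2}BD_2^{1/2}$. For $u,v\in Z_A$ on opposite sides,
\[
W(u,v)=\frac{\pi(u,v)+\pi(v,u)}{2\rho}.
\]
So $W$ defines a weighted graph on $Z_A$ with all degrees $1\pm\eps$, and the expected number of edges $uv$ in $\Gamma$ is $(2+O(\eps))qW(u,v)$. Averaging Lemma~\ref{lem:typical}(c) over the labels of $Z$ gives $\|B^\top D_1B-B^\top B\|\le\eps$ and $\|BD_2B^\top-BB^\top\|\le\eps$. Also $\|D_2\|\le10/\rho$. Writing $\lambda_2$ for the second largest eigenvalue, Weyl's inequality and~\eqref{eq:gap} give
\begin{align*}
s_2(W)^2&=\lambda_2\big(D_2^{1/2}B^\top D_1BD_2^{1/2}\big)
\le\lambda_2\big(D_2^{1/2}B^\top BD_2^{1/2}\big)+10\eps/\rho\\
&=\lambda_2(BD_2B^\top)+10\eps/\rho\le(1-\gamma)^2+11\eps/\rho.
\end{align*}
Thus $s_2(W)\le1-\gamma/2$, and the Laplacian of the weighted graph has second smallest eigenvalue at least $\gamma/2-\eps\ge\gamma/3$. A cut of $Z_A$ whose smaller part has $k$ vertices therefore has weight at least $\gamma k/6$.

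\emph{Actual cuts.} By Chernoff's bound, such a cut has at least $\gamma qk/6$ edges of $\Gamma$, except with probability $\exp(-\Omega(\gamma qk))$. There are at most $(2n)^k$ such cuts, so w.v.h.p.\ this holds for all of them.

Now split $Z_A\cup F_A$ into parts $X$ and $X'$. If at least half of $X$ lies in $F_A$, then at least $q|X|-L^2|X|$ edges leave $X$. The same applies to $X'$. Otherwise, we use the induced cut of $Z_A$. In all cases,
\begin{equation}\label{eq:cut}
e_\Gamma(X,X')\ge\gamma q\min\{|X|,|X'|\}/12.
\end{equation}

\emph{Augmenting paths.} Let $S$ lie on one side, with $|S|\le n'/2$, and let $N(S)$ be its neighbourhood in $\Gamma$. Applying~\eqref{eq:cut} to $X=S\cup N(S)$ gives
\[
2q(1+\xi)|N(S)|-2q(1-\xi)|S|\ge\gamma q|S|/12,
\]
and so $|N(S)|\ge(1+\gamma/25)|S|$.

Given a matching of $Z_A\cup F_A$ that is not perfect, grow alternating paths from its unmatched left vertices. Within $O(L/\gamma)$ steps, they reach either an unmatched right vertex or more than half of the vertices on each side. The same holds for paths grown from the unmatched right vertices. If neither search finds an augmenting path, then the two searches meet. Hence there is always an augmenting path of length $O(L/\gamma)$.

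Each phase of the Hopcroft--Karp algorithm takes linear time and increases the length of a shortest augmenting path. So it ends with a perfect matching after $O(L/\gamma)$ phases. Every edge of $\Gamma$ meets $Z$, and $|Z|\le4\rho n$. The total time is $O(\rho nqL/\gamma)=O(n)$.
\end{proof}

\subsection{Analyzing the Supply of Edges}\label{sec:supply}

\begin{lemma}\label{lem:supply}
If $\kappa$ is a sufficiently small constant, then w.v.h.p.\ the algorithm does not abort.
\end{lemma}

\begin{proof}
Only the second kind of abort remains to be considered. Fix a list $\Lambda(u,\ell)$. Different vertices use different lists, so in the analysis we may let $u$ draw last in every phase. At its turn in phase $r$, call an entry \emph{good} if it leads to a vertex of $V_r$ that nobody has drawn. Stop counting offers for ever if some list of $u$ for layer $r$ then has less than a $1/30$ fraction of good entries. By Lemmas~\ref{lem:ideal} and~\ref{lem:greedy}(b), w.v.h.p.\ this does not happen in any completed colour.

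Until then, given the entire history, each offer to $u$ in the greedy stage is good with probability at least $(1-o(1))(1/30-1/90)>1/50$. With probability at least $1/500$ it is both good and accepted, in which case $u$ becomes matched. By~\eqref{eq:present}, each offer in the clean-up is likewise accepted with probability at least $1/500$. Put $\theta=1-1/500$.

Let $X_c$ be the number of counted offers from $\Lambda(u,\ell)$ in colour $c$. Condition on the earlier colours. The probability that the label of $u$ falls in group $i$ and that $\ell$ falls in group $r$ is $\beta_i\beta_r$, because the two sides are grouped independently. Each draw by $u$ from $V_r$ then takes at most $500/T_r$ offers from this list in expectation. The expected number of such draws is at most
\[
\theta^{r-i-1}\ \text{ if }i<r\le R,\qquad
2q\theta^{R-i}\ \text{ if }i<r=R+1,\qquad
q\ \text{ if }i=r=R+1,
\]
and is zero otherwise. We have $\beta_r/T_r=1/T$ and $\theta^R\le q^{-2}$, and $\beta_i=O((2/\ee)^i)$ for $i\le R$. Hence
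\[
\E[X_c\mid\text{earlier colours}]\le\frac{500}{T}\Big(500+2q\sum_{i=0}^R\beta_i\theta^{R-i}+q\rho\Big)=O(1/T).
\]
Also $0\le X_c\le q^2$. By Azuma's inequality, w.v.h.p.
\[
\sum_cX_c\le O(\kappa d/T)+Lq^2\sqrt d.
\]
For small $\kappa$, this is less than $d/(2500T)\le|\Lambda(u,\ell)|/100$.
\end{proof}

\subsection{Proving Theorem~\ref{thm:main} assuming Lemma~\ref{lem:clusters}}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Lemma~\ref{lem:supply}, w.v.h.p.\ there is no abort. By Lemmas~\ref{lem:ideal} and~\ref{lem:cleanup} and a union bound, w.v.h.p.\ each colour $c\le\kappa d$ obtains a perfect matching of $U_c$. Adding its external edges gives a perfect matching of $G$, and these matchings are edge-disjoint. The preprocessing and the offers take time $O(m)$. All other work takes time $O(n)$ per colour.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $b=C_0+2$, $C=3b+8$ and $N=\lceil m/\Delta\rceil$. We first make the input $\Delta$-regular, with $O(m)$ edges, by merging vertices on the same side and adding edges. A proper colouring of the result gives one of the input. \emph{Greedy merging} fills one group at a time up to total degree at most $\Delta$, and produces $O(N)$ groups.

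If $N\le L^{b+3}$, merge greedily and add vertices and edges to obtain a $\Delta$-regular multigraph on $O(N)$ vertices. Repeatedly find a perfect matching of the underlying simple graph, and remove as many copies of it as possible. There are $O(N^2)$ repetitions, so the time taken is $O(m)+N^{O(1)}=O(m)$.

Now suppose that $N>L^{b+3}$. On each side, merge greedily the vertices of degree greater than $\Delta/L^{b+3}$. Each of these groups has at most $L^{b+3}$ members, so two of them are joined by at most $\mu L^{2b+6}\le\Delta/L^{b+1}$ edges.

Throw the other vertices of each side independently into $2N$ bins, and merge each bin. W.v.h.p.\ every bin has degree at most $\Delta$. Given such a merging of one side, the number of edges between one of its merged vertices and a bin of the other side is a sum of independent terms. Each term, and the total mean, is at most $\Delta/L^{b+3}$. So w.v.h.p.\ the sum is at most $\Delta/L^{b+1}$.

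Add isolated vertices so that the sides have the same size, which is $O(N)$ and at least $2N$. Each side now lacks at least $N\Delta$ edge ends. Pair these missing ends uniformly at random. The number of new edges between two given vertices is hypergeometric with mean at most $\Delta/N$, so w.v.h.p.\ it too is at most $\Delta/L^{b+1}$. The result is $\Delta$-regular, with multiplicity at most $\Delta/L^b$.

While the current degree $k$ exceeds $\Delta/L$, extract a regular spanning subgraph whose degree is a power of two greater than $k/2$. Proposition~\ref{prop:main} applies to it. Give each matching found a new colour, and remove it. Each such step takes linear time and removes a constant fraction of the remaining edges, so these steps take time $O(m)$ in total. Theorem~\ref{thm:COS} colours the remainder in time $O((m/L)\log\Delta)=O(m)$. Exactly $\Delta$ colours are used.

Finally, cut the computation off after $O(m)$ steps, check the colouring, and start again if necessary. This gives an algorithm that is always correct and has expected running time $O(m)$.
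\end{proof}

\subsection{Proving Lemma~\ref{lem:clusters}}\label{sec:clusters}

Near expanders are defined in the appendix. Put $s=L^{15}$. Starting with the whole vertex set, we process a nonempty set $X$ as follows.

\begin{enumerate}
\item[(i)] (\emph{Discarding.}) Each vertex of $X$ samples $s$ of its edges to estimate its degree in $G[X]$. W.v.h.p.\ all errors are at most $d/20$. While some estimate is below $d/3$, discard that vertex from $X$, scan its edges, and subtract them from the estimates of its neighbours. The errors do not change. So a vertex has at most $0.4d$ edges into $X$ when it is discarded, and every survivor has at least $d/4$. Stop if $X$ is now empty.

\item[(ii)] (\emph{Sampling.}) Each vertex of $X$ picks $s$ fresh independent uniform edges of $G$ at that vertex. Those inside $X$ form a multigraph $H$. For a fixed nonempty $S\subseteq X$, Chernoff's bound gives
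\begin{equation}\label{eq:sample}
\big|e_H(S,X\setminus S)-(2s/d)\,e(S,X\setminus S)\big|\le\phi s|S|
\end{equation}
with failure probability $\exp(-\Omega(L^3|S|))$. So w.v.h.p.\ this holds for all $S$. In particular, we can add loops to make $H$ regular of degree $3s$. Run the algorithm of Theorem~\ref{thm:SW}(a) on $H$ independently $L^2$ times. Keep the outputs that satisfy its upper bounds on size and on cut size.

\item[(iii)] (\emph{Cutting.}) If a kept output $S$ has $|S|\ge L^{-16}|X|$, then process $S$ and $X\setminus S$ recursively. By~\eqref{eq:sample}, $e(S,X\setminus S)=O(\phi L^2d|S|)$.

\item[(iv)] (\emph{Forming a cluster.}) Otherwise, remove all kept outputs from $X$ to obtain $Y$. Apply Theorem~\ref{thm:SW}(b) to $Y$ in $G[X]$, made $d$-regular by adding loops. Declare the resulting set $A$ a cluster, and process $X\setminus A$ recursively.
\end{enumerate}

\emph{The clusters.} In (iv), w.v.h.p.\ at least one of the runs succeeded. Then $Y$ is a subset of a near $\phi$-expander of $H$, and so is one itself. By~\eqref{eq:sample}, it is also a near $\phi$-expander of $G[X]$. Since $|X\setminus Y|\le L^{-14}|X|$, Theorem~\ref{thm:SW}(b) applies. It takes time $O(d|X|)$, and gives $|A|\ge|X|/2$ and $e(A,X\setminus A)\le2L^{-14}d|X|$.

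Applying~\eqref{eq:flow} to a single vertex shows that its degree in $G[A]$ is at least $(d/4-\phi d/2)/2\ge d/10$. For $S\subseteq A$ with $|S|\le|A|/2$, the same inequality gives
\[
\phi d|S|\le e(S,A\setminus S)+e(S,X\setminus A)\le2e(S,A\setminus S)+\phi d|S|/2.
\]
This proves (b) and (c).

\emph{The external edges.} Let $k$ be the number of edges cut in steps (iii) and (iv). A vertex lies on the smaller side in (iii) at most $L$ times, and the edges cut in (iv) can be charged to $A$. Hence $k=O(\phi L^3m)=O(m/L^3)$.

Suppose that $t$ vertices are discarded. Each cuts at most $0.4d$ new edges, and has at least $0.6d$ edges that were cut earlier. In this latter count, an edge cut in (iii) or (iv) appears at most twice, and an edge cut in (i) appears at most once. Thus $0.6dt\le2k+0.4dt$. The number of external edges is therefore at most $k+0.4dt\le5k\le m/L$, which proves (a).

\emph{Running time.} The recursion has depth $O(L^{17})$, and the sets at each depth are disjoint. So all sampling and all calls to Theorem~\ref{thm:SW}(a) take time $nL^{O(1)}$, which is $O(m)$ for large $C_0$. Each vertex is discarded at most once, at cost $O(d)$. Step (iv) costs $O(d|A|)$ for the cluster $A$ that it creates. The total is $O(m)$. \qed

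\section{Proof of Theorem~\ref{thm:general}}

We use the reduction to bipartite graphs by random halving of Karloff and Shmoys~\cite{KS}. Give each vertex an independent uniform string of $k=\lceil\log\log n\rceil$ bits. For $1\le i\le k$, let $G_i$ consist of the edges whose ends first differ in bit $i$. Each $G_i$ is bipartite. Let $G_*$ consist of the remaining edges. These graphs can be formed in expected time $O(m)$.

By Chernoff's bound, with probability $1-o(1)$ each $G_i$ has maximum degree
\[
2^{-i}\Delta\pm O\big(\sqrt{2^{-i}\Delta\log n}\big),
\]
and $G_*$ satisfies the same estimate with $i=k$. By Markov's inequality, $G_*$ has at most $2m/\log n$ edges with probability at least $1/2$. Resample until all of this holds.

For large $C'$, Theorem~\ref{thm:main} colours each $G_i$ optimally in linear expected time. The algorithm of~\cite{ABBCSZ} colours $G_*$ with one colour more than its maximum degree, in expected time $O((m/\log n)\log\Delta)=O(m)$. Using disjoint palettes, the total number of colours is $\Delta+O(\sqrt{\Delta\log n})$. \qed

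\section{Conclusion and Open Problems}

Simple bipartite graphs can now be edge-coloured optimally in linear expected time when $\Delta$ is bounded, and when $\Delta$ is at least polylogarithmic. The range in between remains open. Our method needs large degree both for concentration and to pay for the clusters. Multigraphs whose multiplicity is close to $\Delta$ are not covered either. The exponent $C$ from our proof is very large, and the algorithm is not a practical one.

Two further questions are whether the running time can be matched deterministically, and whether the number of colours in Theorem~\ref{thm:general} can be reduced to $\Delta+1$.

\appendix

\section{Concentration Inequalities and Expander Routines}

We state the less familiar tools in the forms used above.

\begin{theorem}[Matrix Hoeffding Inequality, \cite{Tropp}]\label{thm:matrix}
Let $X_i$ be independent symmetric random matrices of order $p$, with $\E X_i=0$ and $X_i^2\preceq Q_i$ for fixed matrices $Q_i$. Put $\sigma^2=\|\sum_iQ_i\|$. Then for $t>0$,
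\[
\Prob\Big[\Big\|\sum_iX_i\Big\|\ge t\Big]\le2p\exp\big(-t^2/(8\sigma^2)\big).
\]
\end{theorem}

\begin{theorem}[Exponential Efron--Stein Inequality, \cite{BLM}]\label{thm:BLM}
Let $f$ be a bounded function of a vector $X$ of independent random variables, and let $f_i$ be its value after the $i$th variable is resampled independently. If $\sum_i\E[(f-f_i)^2\mid X]\le\nu$ almost surely, then for $t>0$,
\[
\Prob[|f-\E f|>t]\le2\exp\big(-t^2/(4\nu)\big).
\]
\end{theorem}

Let $H$ be a $k$-regular multigraph on a set $X$, where a loop adds one to the degree, and put $M=k|X|$. A set $Y\subseteq X$ is a \emph{near $\phi$-expander} if $e_H(S,X\setminus S)\ge\phi k|S|$ for all $S\subseteq Y$ with $|S|\le|Y|/2$.

\begin{theorem}[Cut-Matching and Trimming, \cite{SW}]\label{thm:SW}
Let $0<\phi<1$.
\begin{enumerate}
\item[(a)] There is a randomized algorithm with running time $M((\log M)/\phi)^{O(1)}$ that, with probability at least $1/2$, returns a possibly empty set $S$ with the following properties. It satisfies $|S|\le|X|/2$ and $e_H(S,X\setminus S)=O(\phi k|S|\log^2M)$. Moreover, either $|S|=\Omega(|X|/\log^2M)$, or $X\setminus S$ is a near $\phi$-expander.
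\item[(b)] Let $Y$ be a near $\phi$-expander with $b=e_H(Y,X\setminus Y)\le\phi k|Y|/10$. In time $O(M+b\log M/\phi^2)$ one can find $A\subseteq Y$ with $|A|\ge|Y|-4b/(\phi k)$ and $e_H(A,X\setminus A)\le2b$, such that
\begin{equation}\label{eq:flow}
e_H(S,X\setminus A)\le e_H(S,A\setminus S)+\phi k|S|/2\qquad\text{for all }S\subseteq A.
\end{equation}
\end{enumerate}
\end{theorem}

Inequality~\eqref{eq:flow} records the certificate with which the trimming procedure of~\cite{SW} stops. This is a feasible flow in $H[A]$ in which each edge leaving $A$ supplies $2/\phi$ units, each edge has capacity $2/\phi$, and each vertex absorbs at most $k$ units. Summing the flow constraints over $S$ gives~\eqref{eq:flow}.

\end{document}
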